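\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\eps{\varepsilon}
\def\re{\operatorname{Re}}

\begin{document}

\title{Soliton potentials, the Weierstrass representation,\\
and the linear growth of eigenvalue multiplicities on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\bf \S 1. Introduction}
\end{center}

This article deals with multiple eigenvalues of the Laplace operator in
dimension two. Let $M$ be a closed connected surface, let
$0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of a smooth
metric on $M$, and let $m_k(M)$ be the largest multiplicity of $\lambda_k$
over all metrics. Cheng proved that this number is finite (\cite{Cheng}),
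and by the work of Besson and Nadirashvili (\cite{Bes,N})
\begin{equation}
m_k(M)\le 2k+C(M).
\label{upper}
\end{equation}
For the sphere and $k\ge2$ the bound was lowered to $2k-1$ in \cite{HHN}.
Linear bounds hold also for Schr\"odinger operators and for the Dirichlet
problem in plane domains (\cite{N,HMN}; see \cite{BH} for a detailed account).

On the other hand, the multiplicities of the round sphere grow like
$2\sqrt k$, and for every fixed metric they are $O(\sqrt k)$ by the remainder
estimate in Weyl's law (\cite{Hor}). We know of no earlier examples, on a
fixed surface or among plane domains, with faster growth, and to our knowledge
the true order of $m_k(M)$, between $\sqrt k$ and $k$, has remained an open
problem. We settle it by proving that
\begin{equation}
m_k(M)\ge\left\lfloor\frac{k+5}{2}\right\rfloor
\label{lower}
\end{equation}
for all $M$ and all $k\ge1$. Thus (\ref{upper}) gives the correct order.

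The count of levels in 3.1 and the choice of a soliton as an explicit well
follow Taimanov's study of the kernel of the Dirac operator on
a sphere (\cite{T}). There zero modes are treated as Weierstrass data of
surfaces, and they are produced by soliton potentials on a cylinder whose bound
states lie on the levels admitted by periodicity. We use an analogous potential for a scalar
operator. Solitons with a common axis, as in \cite{T}, must occupy different
levels, which makes their cost quadratic in their number. We place copies of
one soliton at different points of a great circle and use the Weierstrass
representation to turn them so that they do not interact.

In \S 2 we construct non-interacting zero modes with poles and a model
quadratic form which has them in its kernel (Lemmas 1--3).

In \S 3 we show that each pole can be imitated by a small smooth well, made of
a one-soliton potential, which adds only one or two negative eigenvalues
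(Lemmas 4 and 5).

In \S 4 we make the multiplicity exact by the transversality method of
Colin de Verdi\`ere (\cite{CdV1,CdV2}). We prove (\ref{lower}) for the sphere
(Theorem 1) and then in every conformal class on every closed surface
(Theorem 2). For Schr\"odinger operators these theorems give the multiplicity
$k+1$. We also prove that for every $k$ there is a smooth bounded plane domain
whose $k$-th Dirichlet eigenvalue has multiplicity $k$ (Theorem 3).

The Appendix contains a proof of the classical fact about perforated domains
used for Theorem 3.

\begin{center}
{\bf \S 2. Zero modes with poles}
\end{center}

{\bf 2.1. The Weierstrass formula.}

To a smooth real potential $V$ on a surface with a metric $g$ we assign the
form
$$
Q_V(u)=\int\left(|\nabla u|^2-Vu^2\right)dA
$$
on real functions of class $H^1$. It depends only on the conformal structure
and on the density $V\,dA$. The {\sl index} of a form is the largest dimension
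of a subspace on which it is negative definite, and the {\sl nullity} is the
dimension of its kernel. If the surface is closed, $V>0$, and $Q_V$ has index
$k$ and nullity $N\geq1$, then the eigenvalues of the metric $Vg$ satisfy
\begin{equation}
\lambda_{k-1}<1=\lambda_k=\dots=\lambda_{k+N-1}<\lambda_{k+N}.
\label{metric}
\end{equation}

Consider the unit sphere $S^2$ with the metric $4|dz|^2/(1+|z|^2)^2$. We call
a coordinate stereographic if it is obtained from $z$ by a rotation of the
sphere. Two cases, $r=1$ and $r=2$, will be treated together. Put
$V_0=r(r-1)$, write $Q_0$ for $Q_{V_0}$, and consider the equation
\begin{equation}
\Delta u+V_0u=0 .
\label{eq}
\end{equation}
The form $Q_0$ has index $r-1$. Its kernel $E_0$ has dimension $2r-1$: it
consists of the constants for $r=1$ and of the linear functions on $\R^3$ for
$r=2$.

By a {\sl Weierstrass datum} $X$ we mean a meromorphic function $f(z)$ if
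$r=1$ and a meromorphic vector field $f(z)\,\partial/\partial z$ if $r=2$. Put
\begin{equation}
{\cal W}X=f(z)\quad(r=1),\qquad
{\cal W}X=f'(z)-\frac{2\bar zf(z)}{1+|z|^2}\quad(r=2).
\label{W}
\end{equation}
The second expression is the complex divergence of $X$. Hence it has the same
form in all stereographic coordinates, and differentiation gives
$\partial\bar\partial\,{\cal W}X=-2(1+|z|^2)^{-2}{\cal W}X$.
So in both cases $u=\re{\cal W}X$ solves (\ref{eq}) away from the poles of $X$.

For $r=2$ this is the integral-free Weierstrass representation of minimal
surfaces: $u$ is the support function of the surface, and multiplying $X$ by a
unimodular constant gives an associate surface. Its relation to the nullity of
Schr\"odinger operators was used in \cite{MR}.

If $f$ is regular at $0$, then by (\ref{W})
\begin{equation}
\partial_z^r\,(\re{\cal W}X)(0)=\tfrac12f^{(2r-1)}(0).
\label{jet}
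\end{equation}

{\bf 2.2. Non-interacting poles.}

Fix distinct positive numbers $p_1,\dots,p_n$, put $c=e^{i\pi/4}$, and
introduce the stereographic coordinates
$$
z_j=\frac{z-p_j}{1+p_jz},\qquad w_j=e^{-i\pi/(4r)}z_j .
$$
Take $X_j=1/z_j$ for $r=1$ and $X_j=-z_j^{-1}\partial/\partial z_j$ for $r=2$,
and put
$$
S_j=\re\,(c\,{\cal W}X_j).
$$
This is a solution of (\ref{eq}) on $S^2\setminus\{p_j\}$. Explicitly,
\begin{equation}
S_j=\re\frac1{w_j}\quad(r=1),\qquad
S_j=\frac{1+3|w_j|^2}{1+|w_j|^2}\,\re\frac1{w_j^2}\quad(r=2).
\label{S}
\end{equation}

Choose $R<1$ so small that the discs $B_j=\{|w_j|<R\}$ have disjoint closures.
They are smaller than hemispheres, so $Q_0$ is positive definite on
$H^1_0(B_j)$. Define
$$
b_j(u)=\int_0^{2\pi}u\big|_{w_j=Re^{i\varphi}}\cos r\varphi\,d\varphi .
$$
The regular solutions of (\ref{eq}) with the angular factor $\cos r\varphi$
are the multiples of $\re w_j$ for $r=1$ and of
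$(3+|w_j|^2)(1+|w_j|^2)^{-1}\re w_j^2$ for $r=2$. By separation of variables,
every solution $u$ in $B_j$ therefore satisfies
\begin{equation}
b_j(u)=c_0\,\re\,\partial_{w_j}^ru\,\big|_{w_j=0},
\qquad c_0=c_0(r,R)>0.
\label{b}
\end{equation}

\begin{lemma}
We have $b_i(S_j)=0$ for $i\ne j$, and $b_i(u)=0$ for $u\in E_0$.
\end{lemma}

Proof of Lemma 1.

The coordinate $z_j$ is a fractional linear function of $z_i$ with real
coefficients. Hence in the coordinate $z_i$ the datum $X_j$ is given by a
rational function $f$ which has real coefficients and is regular at $0$. Since
$\partial_{w_i}^r=c\,\partial_{z_i}^r$, formula (\ref{jet}) gives
$$
\partial_{w_i}^rS_j\,\big|_{w_i=0}=\tfrac12\,c^2f^{(2r-1)}(0).
$$
This number is purely imaginary, and (\ref{b}) implies the first claim.
The second holds because the functions from $E_0$ contain only angular
frequencies smaller than $r$. The lemma follows.

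For $r=1$ this is the familiar ``magic angle'' of electrostatics: parallel
plane dipoles inclined at $45^\circ$ to the line joining them do not interact.

\begin{lemma}
Add a basis of $E_0$ to $S_1,\dots,S_n$. The pairwise products of these
functions, including the squares, are linearly independent on every nonempty
open subset of $S^2\setminus\{p_1,\dots,p_n\}$.
\end{lemma}

Proof of Lemma 2.

A linear relation has the form
\begin{equation}
\sum_{i,j}a_{ij}S_iS_j+\sum_jl_jS_j+q=0,
\label{rel}
\end{equation}
where $a_{ij}=a_{ji}$, $l_j\in E_0$, and $q$ is a quadratic form in the basis
of $E_0$. All terms are rational in $z$ and $\bar z$, so (\ref{rel}) remains
valid when $\bar z$ is replaced by an independent variable $\tilde z$.

In the coordinate $z$ the datum $X_j$ is given by a real rational function
$f_j$ whose only finite pole is a simple pole at $p_j$. Let $F_j(z,\tilde z)$
be the corresponding expression (\ref{W}). Then
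$$
2S_j=c\,F_j(z,\tilde z)+\bar c\,F_j(\tilde z,z).
$$
The curve $z\tilde z=-1$ contains none of the points $(p_i,p_j)$. Outside this
curve the functions from $E_0$ are regular in $\C^2$, and the only singularity
of $F_j$ is a pole of order $r$ along $z=p_j$ with a constant leading
coefficient $\gamma_j\ne0$. So the coefficient of
$(z-p_i)^{-r}(\tilde z-p_j)^{-r}$ in the Laurent expansion of (\ref{rel}) at
$(p_i,p_j)$ is $a_{ij}\gamma_i\gamma_j/2$. Hence all $a_{ij}$ vanish.

The coefficient of $(z-p_j)^{-r}$ now shows that $l_j(p_j,\tilde z)\equiv0$.
For $r=1$ this means $l_j=0$. For $r=2$ write
$$
l_j=\frac{\alpha(1-z\tilde z)+\beta z+\bar\beta\tilde z}{1+z\tilde z},
\qquad\alpha\in\R,\ \beta\in\C .
$$
We get $\alpha+\beta p_j=0$ and $\bar\beta=\alpha p_j$, so again $l_j=0$.
Finally $q=0$, because a nonzero quadratic form on $\R^3$ does not vanish
identically on the unit sphere. The lemma follows.

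{\bf 2.3. The model form.}

Let $u_j$ be equal to $S_j$ outside $B_j$, and inside $B_j$ to the regular
solution of (\ref{eq}) with the same boundary values. By (\ref{S}), $u_j$ is a
function of $|w_j|$ times $\cos(r\arg w_j)$. Green's formula and Lemma 1 give
\begin{equation}
Q_0(u_j,v)=\kappa\,b_j(v)\quad\mbox{for all }v\in H^1(S^2),\qquad
b_i(u_j)=\beta\,\delta_{ij},
\label{green}
\end{equation}
where $\kappa$ and $\beta>0$ do not depend on $j$. The expansion of $u_j$
contains only spherical harmonics of degree at least $r$. Therefore
$\kappa\beta=Q_0(u_j)>0$. Put
$$
\sigma=\kappa/\beta>0,\qquad Q_*(u)=Q_0(u)-\sigma\sum_{j=1}^nb_j(u)^2 .
$$

\begin{lemma}
The form $Q_*$ has index $r-1$ and nullity $n+2r-1$. Its kernel is spanned by
$E_0$ and $u_1,\dots,u_n$.
\end{lemma}

Indeed, by (\ref{green}) and Lemma 1 this span lies in the kernel and has
dimension $n+2r-1$. The index is at least $r-1$ because $Q_*\le Q_0$. Since
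$Q_0-Q_*$ has rank $n$, the sum of the index and the nullity of $Q_*$ is at
most $n+(r-1)+(2r-1)$. So both lower bounds are equalities.

\begin{center}
{\bf \S 3. Soliton wells}
\end{center}

{\bf 3.1. One-dimensional potentials.}

Represent the sphere without two points as a cylinder with coordinates
$x\in\R$, $\varphi\in\R/2\pi\Z$, and take a density $U(x)\,dx\,d\varphi$.
Zero modes $y(x)e^{\pm im\varphi}$ with $m\ge1$ correspond to bound states of
$-d^2/dx^2-U$ with energy $-m^2$. Such a state on the level $m$ also gives
$2m-1$ negative directions $y(x)e^{im'\varphi}$, $|m'|<m$. If $l$ levels are
occupied, then the nullity is $N\le2l+1$ and the index is
$$
k\ge1+3+\dots+(2l-1)=l^2 .
$$
So $N\le2\sqrt k+1$ for one-dimensional potentials. This is the scalar
counterpart of the count behind Theorem 7 of \cite{T}.

We shall occupy only the level $r$, using the one-soliton potential
\begin{equation}
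U(x)=\frac{2r^2}{\cosh^2rx},
\label{soliton}
\end{equation}
and we shall fold the cylinder to keep only one of its zero modes.

{\bf 3.2. The folded soliton.}

Let $W\,d^2w$ be a smooth nonzero density on $\C$ with compact support and
$W\ge0$. Put $\chi=\sqrt W$. Let $K$ be the compact operator on $L^2(\C)$ with
the kernel
$$
-\frac1{2\pi}\,\chi(w)\log|w-w'|\,\chi(w'),
$$
let $\Pi$ be the orthogonal projection onto $\chi^\perp$, and let $K^0$ be the
restriction of $\Pi K$ to $\chi^\perp$.

A bounded solution of
\begin{equation}
-\Delta u=\nu^{-1}Wu\quad\mbox{on }\C
\label{well}
\end{equation}
satisfies $\int Wu\,d^2w=0$ and is the sum of the constant $u(\infty)$ and the
logarithmic potential of $\nu^{-1}Wu$. Hence the eigenvectors of $K^0$ with an
eigenvalue $\nu>0$ are the functions $\xi=\chi u$, where $u$ is a bounded
solution of (\ref{well}). If $u(\infty)=0$, then moreover $K\xi=\nu\xi$.

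\begin{lemma}
There is such a density, invariant under $w\mapsto-w$ and $w\mapsto\bar w$,
for which

1) $K^0$ has exactly $r-1$ eigenvalues greater than $1$, and $1$ is a simple
eigenvalue;

2) the corresponding unit eigenvector $\xi$ satisfies
$$
K\xi=\xi,\quad \xi(-w)=(-1)^r\xi(w),\quad \xi(\bar w)=\xi(w),\quad
\langle\xi,\chi\re w^r\rangle\ne0 .
$$
\end{lemma}

Proof of Lemma 4.

The map $w=\cosh(x+i\varphi)$ is a branched double covering of $\C$ by the
cylinder, with the deck transformation $(x,\varphi)\mapsto(-x,-\varphi)$. For
even $U$ the density $U\,dx\,d\varphi$ descends to $\C$ and has the required
symmetries. Bounded solutions of (\ref{well}) are then combinations of
$y(x)\cos m\varphi$ with even $y$ and of $y(x)\sin m\varphi$ with odd $y$,
where
$$
-y''+m^2y=\nu^{-1}Uy .
$$
For the potential (\ref{soliton}) the substitution $t=\tanh rx$ turns this
into the associated Legendre equation. Bounded solutions exist exactly for
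$$
\frac2\nu=\Big(j+\frac mr\Big)\Big(j+\frac mr+1\Big),\qquad j=0,1,2,\dots,
$$
and have parity $(-1)^j$. The pair $(j,m)=(0,0)$ gives the constant and no
finite $\nu$. The pair $(1,0)$ gives the odd function $\tanh rx$, which does
not descend. So the only solutions with $\nu\ge1$ are $y(x)\cos m\varphi$ with
$j=0$ and $1\le m\le r$, and $\nu=1$ only for $m=r$.

Now multiply $U$ by a smooth even cut-off function which vanishes near $x=0$
and for large $|x|$. The density on $\C$ becomes smooth and compactly
supported. On the sphere with the coordinate $e^{x+i\varphi}$ the density
(\ref{soliton}) is smooth, and its cut-offs approximate it in $L^2$. By the
min-max principle and the embedding $H^1\subset L^4$, the numbers $\nu$ are
continuous under this approximation, and so are those of each angular mode.
After a further multiplication of $U$ by a constant close to $1$ we obtain 1),
with the eigenfunction $u=y(x)\cos r\varphi$, $y>0$.

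For large $|x|$ the function $y$ is a multiple of $e^{-r|x|}$. Hence
$u(\infty)=0$ and $K\xi=\xi$. The symmetries of $\xi$ are those of
$\cos r\varphi$, and
$$
\int Wu\,\re w^r\,d^2w=2^{1-r}\pi\int_0^\infty Uy\cosh rx\,dx>0 .
$$
The lemma follows.

{\bf 3.3. Shrinking a well.}

Let $w$ be a stereographic coordinate, let $B=\{|w|<R\}$, and let $b$ be the
functional of 2.2 for this disc. Suppose that $Q_V$ is nondegenerate on
$H^1_0(B)$. For $\psi\in H^{1/2}(\partial B)$ let $u$ be the solution of
$\Delta u+Vu=0$ in $B$ with the boundary values $\psi$. We define the
{\sl boundary form}
$$
\Phi_V(\psi)=\int_B\left(|\nabla u|^2-Vu^2\right)dA .
$$

\begin{lemma}
For small $\eps>0$ there are smooth potentials $W_\eps\ge0$ and
$W^\circ_\eps\ge0$, compactly supported in $B$, such that

1) $Q_{V_0+W_\eps}$ is nondegenerate of index $r$ on $H^1_0(B)$, and
$\Phi_{V_0+W_\eps}\to\Phi_{V_0}-\sigma b^2$;

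2) $Q_{V_0+W^\circ_\eps}$ is nondegenerate of index $1$ on $H^1_0(B)$, and
$\Phi_{V_0+W^\circ_\eps}\to\Phi_{V_0}$.

\noindent
The limits are taken as $\eps\to0$ in the norm of forms on
$H^{1/2}(\partial B)$.
\end{lemma}

The proof follows the classical way of obtaining point interactions from
resonant potentials (\cite{AGHH}).

Proof of Lemma 5.

Take $W$ from Lemma 4 and consider the density
$\nu^{-1}\eps^{-2}W(w/\eps)\,d^2w$, where $\nu>0$ is to be chosen. Let $V$ be
the sum of $V_0$ and the potential with this density. Let $G$ be the Dirichlet
Green function of $-\Delta-V_0$ in $B$, and let $A_\eps$ be the operator on
$L^2(\C)$ with the kernel $\chi(w)G(\eps w,\eps w')\chi(w')$.

{\sl Step 1: reduction to $A_\eps$.}
Assume that $\nu$ is not an eigenvalue of $A_\eps$. By the Birman--Schwinger
principle, $Q_V$ is nondegenerate on $H^1_0(B)$ and its index there is the
number of eigenvalues of $A_\eps$ greater than $\nu$.

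Let $u$ and $v$ be the solutions with the boundary values $\psi$ for $V_0$ and
$V$ respectively. Put $h(w)=\chi(w)u(\eps w)$ and $h_1(w)=\chi(w)v(\eps w)$.
Then $h_1=h+\nu^{-1}A_\eps h_1$. Integrating over $B$ we have
$Q_V(v,v)=Q_V(v,u)=Q_0(u,u)-\nu^{-1}\langle h_1,h\rangle$. Therefore
\begin{equation}
\Phi_{V_0}(\psi)-\Phi_V(\psi)=\langle(\nu-A_\eps)^{-1}h,h\rangle .
\label{diff}
\end{equation}
From now on $\|\psi\|\le1$. The derivatives of $u$ near $0$ are then uniformly
bounded, and all error terms below are uniform in $\psi$.

{\sl Step 2: the spectrum of $A_\eps$.}
We have
$$
G(w,w')=-\frac1{2\pi}J(w,w')\log|w-w'|+\Gamma(w,w'),
$$
where $J=1$ for $r=1$, and for $r=2$ the function $J$ is the cosine of the
spherical distance:
\begin{equation}
J=P(w)P(w')+\frac{4\re(w\bar w')}{(1+|w|^2)(1+|w'|^2)},\qquad
P(w)=\frac{1-|w|^2}{1+|w|^2}.
\label{J}
\end{equation}
The function $\Gamma$ is smooth in $B\times B$ by elliptic regularity. For
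$r=2$ this uses the identity $(\Delta+2)\big(J\log(1-J)\big)=4\pi\delta-2-3J$
and the smoothness of $\log(1-J)-2\log|w-w'|$. Also
$\Gamma(-w,-w')=\Gamma(w,w')$, so $\Gamma$ has no linear terms at the origin.
With $\Lambda=\frac1{2\pi}\log\frac1\eps+\Gamma(0,0)$ we obtain, on the support
of $W$,
\begin{equation}
G(\eps w,\eps w')=\Lambda J(\eps w,\eps w')-\frac{\log|w-w'|}{2\pi}
+O\big(\eps^2(1+|\log|w-w'||)\big).
\label{G}
\end{equation}
In particular
\begin{equation}
A_\eps=\Lambda\,\chi\otimes\chi+K+o(1),\qquad\Lambda\to+\infty .
\label{A}
\end{equation}

Exactly one eigenvalue of $A_\eps$ tends to $+\infty$. Inverting the block
matrix for the splitting $\R\chi\oplus\chi^\perp$, we see that
$(\zeta-A_\eps)^{-1}\to(\zeta-K^0)^{-1}\Pi$ in norm, locally uniformly in
$\zeta$ outside the spectrum of $K^0$. By Lemma 4, $A_\eps$ has a simple
eigenvalue $\alpha_\eps\to1$ with a unit eigenvector $\xi_\eps\to\xi$. The
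other eigenvalues stay away from $1$, and $r$ of them are greater than $1$.
Since $A_\eps$ commutes with $w\mapsto-w$ and $w\mapsto\bar w$, the vector
$\xi_\eps$ has the same symmetries as $\xi$.

Take $\nu=\alpha_\eps+\tau\eps^{2r}$ with a constant $\tau>0$. Then the index
on $H^1_0(B)$ is $r$, and
$$
(\nu-A_\eps)^{-1}=\frac{\xi_\eps\otimes\xi_\eps}{\tau\eps^{2r}}+Z_\eps ,
$$
where the operators $Z_\eps$ are uniformly bounded. By (\ref{A}),
$(\nu-A_\eps)\chi=-\Lambda\|\chi\|^2\chi+O(1)$. Applying $Z_\eps$ gives
$Z_\eps\chi=O(1/\Lambda)$. Since $h=u(0)\chi+O(\eps)$, formula (\ref{diff})
becomes
\begin{equation}
\Phi_{V_0}(\psi)-\Phi_V(\psi)=
\frac{\langle h,\xi_\eps\rangle^2}{\tau\eps^{2r}}+o(1).
\label{main}
\end{equation}

{\sl Step 3: the resonant term.}
We claim that
\begin{equation}
\langle h,\xi_\eps\rangle=\eps^r\big(c_1b(\psi)+o(1)\big),\qquad c_1\ne0 .
\label{claim}
\end{equation}
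For $r=1$ we have $u=u(0)+\re(a_1w)+O(|w|^2)$. The symmetries of $\xi_\eps$
give
$$
\langle h,\xi_\eps\rangle=
\eps\,(\re a_1)\langle\chi\re w,\xi_\eps\rangle+O(\eps^2),
$$
and (\ref{claim}) follows from (\ref{b}) and Lemma 4.

For $r=2$ the angular mean of $u$ is $u(0)P$, so that
$$
u=u(0)P+\re(a_1w)+\re(a_2w^2)+O(|w|^3).
$$
Put $\chi_\eps(w)=\chi(w)P(\eps w)$, so that $\chi_\eps=\chi+O(\eps^2)$. The
symmetries give
$$
\langle h,\xi_\eps\rangle=u(0)\langle\chi_\eps,\xi_\eps\rangle+
\eps^2(\re a_2)\langle\chi\re w^2,\xi_\eps\rangle+O(\eps^3).
$$
It remains to show that $\langle\chi_\eps,\xi_\eps\rangle=o(\eps^2)$.

The second term of (\ref{J}) is odd in $w'$. Hence on even functions
(\ref{G}) yields
\begin{equation}
A_\eps=\Lambda\,\chi_\eps\otimes\chi_\eps+K+O(\eps^2).
\label{even}
\end{equation}
Let $\xi'$ be the projection of $\xi$ onto $\chi_\eps^\perp$. It is even and
$\xi'=\xi+O(\eps^2)$. Since $K\xi=\xi$, we get
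$A_\eps\xi'=\xi'+O(\eps^2)$. All eigenvalues other than $\alpha_\eps$ stay away
from $1$, so $\alpha_\eps=1+O(\eps^2)$ and $\xi_\eps=\xi+O(\eps^2)$. Applying
(\ref{even}) to $\xi_\eps$ we find
$$
\Lambda\,\langle\chi_\eps,\xi_\eps\rangle\,\chi_\eps=
(\alpha_\eps-K)\xi_\eps+O(\eps^2)=O(\eps^2).
$$
As $\Lambda\to\infty$, this proves (\ref{claim}).

Statement 1) follows from (\ref{main}) and (\ref{claim}) with
$\tau=c_1^2/\sigma$. For statement 2) take a fixed $\nu>\|K^0\|$. Then only one
eigenvalue of $A_\eps$ exceeds $\nu$, the operators $(\nu-A_\eps)^{-1}$ are
uniformly bounded, and $(\nu-A_\eps)^{-1}\chi=O(1/\Lambda)$ as above. So
(\ref{diff}) tends to zero. The lemma follows.

\begin{center}
{\bf \S 4. Multiple eigenvalues}
\end{center}

{\bf 4.1. Stability of a kernel.}

We use the following form of the transversality principle. All forms in it are
bounded symmetric forms on a fixed real Hilbert space.

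{\bf Lemma A.} (Colin de Verdi\`ere, \cite{CdV1,CdV2})
{\sl Let $q_t$ be a $C^1$-family of forms, with $t$ near $0$ in a
finite-dimensional space $T$. Let $q_0$ be the sum of a coercive form and a
compact form, with index $k$ and kernel $E$. Assume that the derivative of
$t\mapsto q_t|_E$ at $0$ is an isomorphism of $T$ onto the space of symmetric
forms on $E$. Then for every small $\delta>0$ there is $\eta>0$ such that each
continuous family $\tilde q_t$, $|t|\le\delta$, with
$\|\tilde q_t-q_t\|\le\eta$ contains a form of index $k$ and nullity $\dim E$.
The kernel of this form tends to $E$ as $\delta,\eta\to0$.}

We recall the argument. A form $q$ close to $q_0$ is invertible of index $k$ on
$E^\perp$. Its Schur complement $C(q)$ is a form on $E$ which depends smoothly
on $q$. If $C(q)=0$, then $q$ has index $k$ and its kernel is the graph of a
small operator $E\to E^\perp$. Since $C(q_t)=q_t|_E+O(|t|^2)$, the map
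$t\mapsto C(q_t)$ has degree $\pm1$ on a small ball $|t|\le\delta$. So does
every uniformly close map, and such a map has a zero.

\begin{definition}
A form on a space of functions has type $(k,N)$ over an open set $O$ if it has
index $k$ and nullity $N$ and, for a basis $v_1,\dots,v_N$ of its kernel, the
products $v_iv_j$, $i\le j$, are linearly independent on $O$.
\end{definition}

For such a form $q$ there is a subspace $T\subset C_0^\infty(O)$ on which the
integrals $\int t\,v_iv_j\,dA$, $i\le j$, are linear coordinates. We apply
Lemma A to $q_t(u)=q(u)-\int tu^2dA$. Linear independence is an open
condition, and we obtain

\begin{corollary}
Let a form $q$ on $H^1$ be the sum of a coercive form and a compact form, and
let it have type $(k,N)$ over $O$. For every $\delta>0$ and every form $q'$
close enough to $q$ there is $t\in C_0^\infty(O)$ such that $\sup|t|<\delta$
and the form $q'(u)-\int tu^2dA$ has type $(k,N)$ over $O$.
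\end{corollary}

We shall also {\sl eliminate} subdomains. If $Q_V$ is nondegenerate on
$H^1_0(B)$, then $H^1$ is the $Q_V$-orthogonal sum of $H^1_0(B)$ and the space
of functions which solve $\Delta u+Vu=0$ in $B$. Restriction identifies the
latter space with $H^1$ of the complement of $B$. On it $Q_V$ equals the
integral over the complement plus the boundary form $\Phi_V$. Passing to this
reduced form lowers the index by the index of $Q_V$ on $H^1_0(B)$ and replaces
the kernel by its isomorphic restriction to the complement.

{\bf 4.2. The sphere.}

\begin{theorem}
For every $k\ge1$ there exist

1) a smooth potential $V$ on $S^2$ such that $-\Delta-V$ has exactly $k$
negative eigenvalues and a kernel of dimension $k+1$;

2) a smooth metric on $S^2$ such that $\lambda_{k-1}<\lambda_k$ and $\lambda_k$
has multiplicity $\lfloor(k+5)/2\rfloor$.
\end{theorem}

Proof of Theorem 1.

For 1) take $r=1$, $n=k$, and $e=0$. For 2) take $r=2$ and write $k=2n+1+e$
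with $e\in\{0,1\}$. If $e=1$, add to $B_1,\dots,B_n$ one more disc $B_{n+1}$ of
the same radius, with $R$ so small that all closures are disjoint. Let $\Omega$
be the complement of these closures, and fix an open disc $O$ with
$\bar O\subset\Omega$.

On each $H^1_0(B_j)$ the model form $Q_*$ coincides with $Q_0$ and is positive
definite. Eliminating the discs from $Q_*$ we get a form $q$ on $H^1(\Omega)$.
Its boundary terms are $\Phi_{V_0}-\sigma b_j^2$ for $j\le n$ and $\Phi_{V_0}$
for $j=n+1$. By Lemmas 2 and 3, $q$ has type $(r-1,\,n+2r-1)$ over $O$.

Now add to $V_0$ the well $W_\eps$ in each $B_j$, $j\le n$, written in the
coordinate $w_j$. If $e=1$, add also $W^\circ_\eps$ in $B_{n+1}$. Call the
result $V_\eps$. By Lemma 5, elimination of the discs from $Q_{V_\eps}$ gives a
form which tends to $q$ in norm. By Corollary 1, for small $\eps$ there is
$t\in C_0^\infty(O)$ with $\sup|t|<1/2$ such that the reduced form of
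$V=V_\eps+t$ has the same type as $q$.

The eliminated discs carry the index $rn+e$. Hence $Q_V$ has type
$$
(r-1+rn+e,\ n+2r-1)
$$
over $O$. For $r=1$ this is $(k,k+1)$. For $r=2$ this is $(k,n+3)$, and
$n+3=\lfloor(k+5)/2\rfloor$. In the latter case $V>3/2$, and (\ref{metric})
applies. The proof is complete.

{\bf 4.3. Arbitrary closed surfaces.}

\begin{theorem}
Let $(M,g)$ be a closed connected Riemannian surface. Both statements of
Theorem 1 hold on $M$, the first for the Laplacian of $g$ and the second with a
metric conformal to $g$.
\end{theorem}

Proof of Theorem 2.

Take $V$ and $O$ from the preceding proof. Cutting $V$ off near a point of
$\Omega\setminus\bar O$ changes $V$ arbitrarily little in $L^2$, and hence
changes $Q_V$ arbitrarily little in norm. By Corollary 1 we may thus assume
that $V=0$ on a disc $B_0=\{|w|<R_0\}$ whose closure does not meet $\bar O$.
In case 2) we keep all corrections so small that $V\ge0$ everywhere and $V>1$
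on $O$.

Identify $\{|w|\ge\eps\}\subset S^2$ conformally with a coordinate disc in $M$.
Transfer the density $V\,dA$ and extend it by zero to the rest $M'$ of $M$.
This replaces $B_0$ by the union $B_0^\eps$ of $M'$ and the annulus
$\eps\le|w|<R_0$. On both $B_0$ and $B_0^\eps$ the form is the Dirichlet
integral. So it is positive definite on $H^1_0$, and the boundary form is the
least Dirichlet integral of an extension.

Put $L=\log(R_0/\eps)$ and $\psi=\sum\psi_me^{im\varphi}$. The boundary form of
$B_0$ is $2\pi\sum|m||\psi_m|^2$. That of $B_0^\eps$ lies between
$$
2\pi\sum_{m\ne0}|m|\tanh(|m|L)\,|\psi_m|^2\qquad\mbox{and}\qquad
2\pi\sum_{m\ne0}|m|\coth(|m|L)\,|\psi_m|^2 .
$$
For the lower bound discard the integral over $M'$, and for the upper bound use
the extensions equal to $\psi_0$ on $M'$. So the boundary forms converge in
norm as $\eps\to0$, and Corollary 1 gives a potential on $M$ of the same type.

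In case 2) add a small positive constant to this potential and apply
Corollary 1 once more. The potential becomes strictly positive, and
(\ref{metric}) applies. The proof is complete.

{\bf 4.4. Plane domains.}

Let $D$ be a disc in the plane and let $\mu$ be a positive continuous function
on $\bar D$. For small $s>0$ consider the points $x\in s\Z^2\cap D$ whose
distance from $\partial D$ exceeds $s$. Let $D_s(\mu)$ be obtained from $D$ by
removing the closed discs with these centres and the radii
$$
\rho_x=\exp\left(-\frac{2\pi}{s^2\mu(x)}\right).
$$
Denote by $G_s(\mu)$ the inverse of the Dirichlet Laplacian of $D_s(\mu)$,
extended by zero to an operator on $L^2(D)$. Denote by $G(\mu)$ the inverse of
$-\Delta+\mu$ on $D$ with the Dirichlet condition.

{\bf Lemma B.} (cf. Cioranescu--Murat, \cite{CM})
{\sl As $s\to0$, $G_s(\mu)\to G(\mu)$ in the operator norm, uniformly on
compact sets of positive functions $\mu\in C(\bar D)$.}

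A proof is given in the Appendix. As usual, we number the Dirichlet eigenvalues
$\lambda^D_1<\lambda^D_2\le\dots$ starting from one.

\begin{theorem}
For every $k\ge2$ there is a bounded connected domain in $\R^2$ with smooth
boundary for which
$$
\lambda^D_{k-1}<\lambda^D_k=\dots=\lambda^D_{2k-1}<\lambda^D_{2k}.
$$
\end{theorem}

Proof of Theorem 3.

The proof of Theorem 1 with $r=1$ gives a potential of type $(k-1,k)$ over $O$.
It vanishes on a disc $B_0=\{|w|<R_0\}$ away from $\bar O$. Remove the disc
$\{|w|\le\eps\}$ and impose the Dirichlet condition on its boundary. In the
notation of 4.3, the boundary form of $B_0$ is replaced by
$$
\frac{2\pi}{L}|\psi_0|^2+2\pi\sum_{m\ne0}|m|\coth(|m|L)\,|\psi_m|^2 ,
$$
which converges to it in norm. Apply Corollary 1 and pass to the coordinate
$1/w$. We get a Euclidean disc $D$ and a smooth function $V$ on $\bar D$ such
that $Q_V$ on $H^1_0(D)$ has type $(k-1,k)$ over $O$.

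Choose $T\subset C_0^\infty(O)$ as in 4.1. Fix $\lambda>\max|V|$ and put
$\mu_t=\lambda-V-t$, which is positive for small $t\in T$. Consider the forms
$$
q_t(v)=\|v\|^2-\lambda\langle G(\mu_t)v,v\rangle,\qquad
\tilde q_t(v)=\|v\|^2-\lambda\langle G_s(\mu_t)v,v\rangle
$$
on $L^2(D)$. The form $q_0$ has index $k-1$ and the same kernel $E$ as $Q_V$.
On $E$ we have $G(\mu_0)=\lambda^{-1}$, so the derivative of $q_t|_E$ at $0$ is
$t\mapsto-\lambda^{-1}\int tv^2$. This is an isomorphism.

For fixed $s$ the radii of the holes depend smoothly on $t$, and so
$\tilde q_t$ is continuous in $t$. By Lemmas A and B, for small $s$ some form
$\tilde q_t$ has index $k-1$ and nullity $k$. This means that $D_s(\mu_t)$ has
exactly $k-1$ eigenvalues below $\lambda$ and that $\lambda$ is its eigenvalue
of multiplicity $k$. The proof is complete.

\begin{center}
{\bf \S 5. Final remarks}
\end{center}

1) We have found the order of growth but not the best constant. By
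(\ref{upper}) and (\ref{lower}), the limit points of $m_k(M)/k$ lie in
$[1/2,2]$. For Schr\"odinger operators and for plane domains the corresponding
interval is $[1,2]$.

\begin{problem}
Does $m_k(M)/k$ have a limit, and what is it?
\end{problem}

2) The domains of Theorem 3 have many holes. We make no claim about simply
connected domains.

3) For the Dirac operator on the sphere, the quadratic bound for the Willmore
functional obtained in \cite{T} by counting levels holds for all potentials.
This was conjectured in \cite{T} and proved in \cite{FLPP}. Theorem 1 shows
that the quadratic bound for the index obtained by the same count in 3.1 has no
such extension. The construction depends on the kernel being only a real vector
space: Lemma 1 fails if one of the data $X_j$ is multiplied by $i$.

\vskip8mm

\begin{center}
{\bf Appendix. Perforated domains}
\end{center}

We prove Lemma B by the method of test functions from \cite{CM}. Let $s\to0$
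along a sequence, let $\mu_s\to\mu>0$ uniformly, and let $g_s\to g$ weakly in
$L^2(D)$. Then $G(\mu_s)g_s\to G(\mu)g$ strongly. So it suffices to show that
$u_s=G_s(\mu_s)g_s$ also tends to $G(\mu)g$ strongly in $L^2$. The functions
$u_s$ are bounded in $H^1_0(D)$. We may therefore assume that they converge to
some $u$ weakly in $H^1_0$ and strongly in $L^2$.

Define $\theta_s$ to be $0$ in the holes,
$$
\theta_s(y)=\frac{\log(|y-x|/\rho_x)}{\log(s/2\rho_x)}
\qquad\mbox{for }\rho_x\le|y-x|\le s/2,
$$
and $1$ elsewhere. The Dirichlet integral of $\theta_s$ over one annulus is
$$
m_x=\frac{2\pi}{\log(s/2\rho_x)}=s^2\big(\mu(x)+o(1)\big).
$$
Thus $\nabla\theta_s$ is bounded in $L^2$. Also $\theta_s\to1$ in $L^2$, so
$\nabla\theta_s\to0$ weakly.

For $v\in H^1_0(D_s(\mu_s))$ let $v_x$ be the mean of $v$ over the circle
$|y-x|=s/2$. Green's formula gives
$\int\nabla\theta_s\cdot\nabla v=\sum_xm_xv_x$. By the trace and Poincar\'e
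inequalities, $v_x$ differs from the mean of $v$ over the square of side $s$
centred at $x$ by at most an absolute constant times the $L^2$-norm of
$\nabla v$ on this square. Summing over the $O(s^{-2})$ squares, which cover
$D$ up to a set of area $O(s)$, we obtain
$$
\int\nabla\theta_s\cdot\nabla v=\int\mu v+o(1)\|v\|_{H^1}.
$$

Now test the equation $-\Delta u_s=g_s$ with $\phi\theta_s$, where
$\phi\in C_0^\infty(D)$:
$$
\int g_s\phi\theta_s=\int\theta_s\nabla u_s\cdot\nabla\phi
+\int\nabla\theta_s\cdot\nabla(\phi u_s)
-\int u_s\nabla\phi\cdot\nabla\theta_s .
$$
In the limit we get $\int g\phi=\int\nabla u\cdot\nabla\phi+\int\mu u\phi$,
that is, $u=G(\mu)g$. Lemma B follows.

\end{document}
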